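\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\mult}{mult}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\title{\bfseries Jucys-Murphy elements, zonal spherical functions, and
random tilings of hyperbolic surfaces}
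\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a uniformly random closed surface tiled by $2n$ copies of a compact
hyperbolic Coxeter polygon. We prove that the associated representation of the
reflection group converges strongly to the regular representation.
In particular, the analogue of Friedman's theorem holds for random $d$-regular
triangulations with $d\ge 7$, whether or not orientability is imposed.
The proof uses the content eigenvalues of odd-numbered Jucys-Murphy elements.
They also give a Fomin-Lulov bound, with the optimal exponent, for zonal spherical functions.

\noindent
\emph{Mathematics Subject Classification:} 05E05, 05C80, 20C30, 20F55, 60B20.
\end{abstract}

\section{Introduction}

Let $P$ be a compact convex polygon in the hyperbolic plane $\bH$ with angles
$\pi/m_1,\dots,\pi/m_r$, where the $m_i\ge2$ are integers. Its area is $2\pi\kappa$, with
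\begin{equation}\label{eq:kappa}
\kappa=\sum_{i=1}^r\Big(\frac12-\frac1{2m_i}\Big)-1>0 .
\end{equation}
The reflections in its sides generate the Coxeter group
$$
W=\langle s_1,\dots,s_r \mid s_i^2=(s_is_{i+1})^{m_i}=e\rangle,\qquad s_{r+1}=s_1 .
$$
To glue $2n$ copies of $P$ along corresponding sides is to choose $r$ perfect matchings
of $\{1,\dots,2n\}$. The result is a smooth closed hyperbolic surface exactly when, for each $i$,
the $i$-th and $(i+1)$-st matchings together form cycles of length $2m_i$ only.
Let $X_n$ be the set of such gluings. For the triangle with $(m_1,m_2,m_3)=(d,2,3)$, $d \ge 7$,
they encode the triangulations of closed surfaces in which every vertex has degree $d$.

Three questions arise. How large is $X_n$? Does a random element look locally like the tiling
of $\bH$? Is its spectral gap as large as that of the infinite tiling?

For free groups the last question was answered by Friedman \cite{F}, who proved that random
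regular graphs are almost Ramanujan. Bordenave and Collins \cite{BC} extended this to
\emph{strong convergence}, that is, convergence of the norm of every element of the group algebra.
For orientable surface groups, the local question was answered by Magee and Puder \cite{MP}, and
strong convergence was proved by Magee, Puder and van Handel \cite{MPH}.
Puder and Zimhoni \cite{PZ} obtained local statistics for free products of finite, free and surface groups.

Cocompact planar groups with torsion are the next case. For the rotation subgroup of $W$,
which corresponds to orientable surfaces, the counting problem is solved by Frobenius' formula and the
character bound of Fomin and Lulov \cite{FL}; see Liebeck and Shalev \cite{LiS}.
For $W$ itself, characters have to be replaced by the zonal spherical functions $\omega^\lambda$ of the
Gelfand pair $(S_{2n},H_n)$, where $H_n$ is the hyperoctahedral group (see \cite{GJ}).
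The rim hook rule used in \cite{FL} is not available for them.
As far as we know, all three questions have been open for $W$, and the last two for its rotation subgroup.

Our aim is to answer them for every $P$. We first prove that
$$
|\omega^\lambda_{(m,m,\dots,m)}|\le C_{m,\eps}\,(f^{2\lambda})^{-\frac12+\frac1{2m}+\eps}
$$
for all $\lambda$, where $f^{2\lambda}$ is the dimension of the corresponding representation of $S_{2n}$.
This gives the asymptotics of $|X_n|$. Next, let $\pi_n$ be the representation of $W$ on
vectors in $\bC^{2n}$ of sum zero defined by a uniform element of $X_n$, and let $\reg$ be the regular
representation of $W$. We prove that
$$
\|\pi_n(x)\|\longrightarrow\|\reg(x)\| \qquad\text{in probability, for every } x\in\bC[W].
$$
Thus the largest modulus of a non-trivial eigenvalue of a random $d$-regular triangulation tends to the spectral radius
of the $d$-regular triangulation of the plane. The same holds for orientable surfaces.

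The starting point is the work of Matsumoto \cite{Mat}. He showed that a symmetric function of the
Jucys-Murphy elements $J_1,J_3,\dots,J_{2n-1}$ acts on $\omega^\lambda$ by evaluation at modified contents,
and he studied these evaluations for a general Jack parameter $\alpha$, together with the duality
$\alpha\leftrightarrow1/\alpha$. We use this idea in three places.
First, the sum of contents grows when boxes are moved to the first row, and this allows us to remove a row of $\lambda$
at a small cost. The dual parameter $\alpha=1/2$ removes a column.
Second, differences of content sums locate the poles of the relevant expectations as functions of $n$.
Third, the element $J_{2n-1}$ controls the reflection of a closed geodesic at a side of $P$.

Several other ideas are borrowed. Induction on rows and columns, with a simplified dimension, follows
Larsen and Shalev \cite{LaS}. Triangular recursions from the Laplace-Beltrami operator are classical; see \cite{St,CJ}.
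The state sum in Section \ref{sec:billiard} is a version with mirrors of the Wilson loop formula of
two-dimensional gauge theory \cite{Wi}; we estimate it by the Gauss-Bonnet formula.
The passage from traces to norms is the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV},
arranged as in \cite{MPH}, with the positivity argument of Magee and de la Salle \cite{MS}.

Section \ref{sec:prep} fixes notation. Sections \ref{sec:row} and \ref{sec:FL} deal with zonal spherical functions.
The main theorem is stated in Section \ref{sec:main} and proved in Sections \ref{sec:expansion}--\ref{sec:proof}.
Section \ref{sec:orientable} treats orientable surfaces, and Section \ref{sec:examples} contains examples and questions.

\section{Preparations}\label{sec:prep}

We write $N=2n$. The letters $C,c$ denote positive constants which may change from line to line.
They may depend on $P$ and on data fixed in the statement at hand, but not on $n$.

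\subsection{Partitions and dimensions}

For $\mu\vdash N$, let $V_\mu$ be the irreducible real orthogonal representation of $S_N$, with character
$\chi^\mu$ and dimension $f^\mu$. Let $\bar\mu$ be $\mu$ without its first row.
We call $\lev(\mu)=|\bar\mu|$ the \emph{level} of $\mu$.
If $\beta\subset\mu$ has $N-q$ boxes, then $f^\beta\le f^\mu\le N^qf^\beta$.
For bounded level, $f^\mu$ is of order $N^{\lev(\mu)}$.
For $\lambda\vdash n$ we put $D_\lambda=f^{2\lambda}$, where $2\lambda=(2\lambda_1,2\lambda_2,\dots)$.

\begin{lem}\label{lem:dim}
Let $\lambda\vdash n$ have level $k\ge1$. Then $D_\lambda\ge(n/k-1)^{2k}$ if $k\le n/4$, and
$D_\lambda\ge e^{cn}$ if $k>n/4$ and $n$ is large. Consequently, for fixed $s>0$ and large $n$,
\begin{equation}\label{eq:zeta}
\sum_{\lev(\lambda)>k}D_\lambda^{-s}\le n^{-s(k+1)/2}\qquad(0\le k\le n^{1/3}).
\end{equation}
\end{lem}

\begin{proof}
Let $k\le n/4$. Put $1,\dots,2k$ in the first row of $2\lambda$, and any $2k$ of the other numbers below it.
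This gives $D_\lambda\ge\binom{2n-2k}{2k}$, and the first bound follows.

Let $k>n/4$. If $\lambda_1\ge n/20$, apply the first bound to a subdiagram with the same first row and of level
$\lfloor n/60\rfloor$. If $\lambda'_1\ge n/20$, use the fact that $D_{(1^l)}$ is the $l$-th Catalan number.
Otherwise all hooks of $2\lambda$ have length at most $3n/20$, and the hook formula gives the second bound.

In \eqref{eq:zeta}, a level $j\le\sqrt n/2$ contributes at most $2^jn^{-sj}$.
A higher level $j$ contributes at most $e^{C\sqrt j-csj}$.
\end{proof}

\subsection{Perfect matchings and Jucys-Murphy elements}

We refer to \cite[VII.2]{Mac}. Let $\cM$ be the set of perfect matchings of $\{1,\dots,N\}$, viewed as
involutions without fixed points. The \emph{type} of a pair $s,t\in\cM$ is the partition of $n$ formed by
the half-lengths of the cycles of their union. We have $L^2(\cM)=\bigoplus_{\lambda\vdash n}V_{2\lambda}$.
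There are unit vectors $v^\lambda_s\in V_{2\lambda}$ with $gv_s^\lambda=v^\lambda_{gsg^{-1}}$, and
$$
\omega^\lambda(s,t)=\langle v^\lambda_s,v^\lambda_t\rangle
$$
depends only on the type $\rho$ of $(s,t)$. We also write it as $\omega^\lambda_\rho$.

With respect to the uniform probability on $\cM$, the orthogonal projection $E_\lambda$ onto $V_{2\lambda}$ has kernel
$D_\lambda\omega^\lambda(s,t)$. Given $s$, there are $2^{n-\ell(\rho)}n!/z_\rho$ matchings $t$ of type $\rho$, where
$z_\rho$ is the order of the centralizer of a permutation of cycle-type $\rho$.
The uniform law on these matchings has density
\begin{equation}\label{eq:kernel}
K_\rho(s,t)=\sum_{\lambda\vdash n}D_\lambda\,\omega^\lambda_\rho\,\omega^\lambda(s,t).
\end{equation}

The Jucys-Murphy elements are $J_k=\sum_{i<k}(i\ k)$. On the constituent $V_\beta$ of the restriction of $V_\mu$ to
$S_{N-1}$, the element $J_N$ acts by $j-i$, where $(i,j)$ is the box $\mu/\beta$. Put
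$$
c_\alpha(\lambda)=\sum_{(i,j)\in\lambda}\big(\alpha(j-1)-(i-1)\big).
$$
Let $s=(1\ 2)\cdots(N-1\ N)$. By \cite[Theorem 4.1]{Mat}, the sum $J_1+J_3+\dots+J_{N-1}$ acts on $v_s^\lambda$
by $c_2(\lambda)$. Its $n(n-1)$ transpositions lie in one double coset of $H_n$, so that
\begin{equation}\label{eq:JM}
\langle v^\lambda_s,J_{N-1}v^\lambda_s\rangle=\frac2n\,c_2(\lambda).
\end{equation}

\subsection{Jack functions}

The following facts can be found in \cite[VI]{Mac} and \cite{St}. Let $\alpha\in\{1/2,1,2\}$, and equip symmetric
functions with the scalar product $\langle p_\rho,p_\sigma\rangle=\delta_{\rho\sigma}\alpha^{\ell(\rho)}z_\rho$.
The Jack functions $Q_\lambda=Q_\lambda^{(\alpha)}$ are orthogonal, and
$$
\|Q_\lambda\|^2=b_\lambda=\prod_{(i,j)\in\lambda}
\frac{\alpha(\lambda_i-j)+\lambda'_j-i+1}{\alpha(\lambda_i-j)+\lambda'_j-i+\alpha}.
$$
A diagram with $n$ boxes is covered by at most $2\sqrt n$ rows and columns. Hence
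\begin{equation}\label{eq:b}
|\log b_\lambda|\le C\sqrt n\log(n+1).
\end{equation}

Put $\partial_i=i\,\partial/\partial p_i$. The adjoint of multiplication by $p_i$ is $\alpha\partial_i$, and
$\partial_iQ_\nu$ is a combination of the $Q_\mu$ with $\mu\subset\nu$. The functions $g_a=Q_{(a)}$ satisfy
$$
\langle g_a,p_\rho\rangle=1\quad(\rho\vdash a),\qquad \partial_ig_a=g_{a-i}/\alpha,\qquad
\sum_{l\ge1}p_lg_{a-l}=\alpha a g_a .
$$
By Pieri's rule, $g_aQ_\mu$ is a combination of those $Q_\beta$ for which $\beta/\mu$ is a horizontal $a$-strip,
and $Q_\lambda$ has coefficient $1$ in $g_{\lambda_1}Q_{\bar\lambda}$.
The $\alpha$-extension of the sum of the odd-numbered Jucys-Murphy elements is the Laplace-Beltrami operator
$$
\cL=\frac\alpha2\sum_{i,j}p_{i+j}\partial_i\partial_j+\frac12\sum_{i,j}p_ip_j\partial_{i+j}
+\frac{\alpha-1}2\sum_i(i-1)p_i\partial_i,\qquad \cL Q_\lambda=c_\alpha(\lambda)Q_\lambda .
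$$

For $\alpha=2$ we have
\begin{equation}\label{eq:B}
\omega^\lambda_\rho=\frac{\langle Q_\lambda,p_\rho\rangle}{B_\lambda},\qquad
B_\lambda=\frac{n!}{\prod_{(i,j)\in\lambda}\big(\lambda_i-j+1+(\lambda'_j-i)/2\big)} .
\end{equation}
The hook formula gives $B_\lambda^2=4^n\binom{2n}n^{-1}b_\lambda D_\lambda$, so that
\begin{equation}\label{eq:BD}
B_\lambda=e^{o(n)}D_\lambda^{1/2}
\end{equation}
uniformly in $\lambda$. Finally, duality gives
\begin{equation}\label{eq:dual}
|\langle Q^{(2)}_\lambda,p_\rho\rangle|=2^{\ell(\rho)}\,b^{(2)}_\lambda\,
|\langle Q^{(1/2)}_{\lambda'},p_\rho\rangle|,
\end{equation}
where each scalar product is taken with its own parameter.

\section{Removing the first row}\label{sec:row}

\begin{prop}\label{prop:row}
Let $\lambda\vdash n$, and put $a=\lambda_1$, $\nu=\bar\lambda$, $t=|\nu|$. There is an expansion
\begin{equation}\label{eq:row}
Q_\lambda=\sum_{\mu\subset\nu}u_\mu\,g_{n-|\mu|}Q_\mu,\qquad u_\nu=1,
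\end{equation}
with the following properties.
\begin{enumerate}
\item If $a\ge\sqrt t$, then $\sum_\mu|u_\mu|\le\exp\big(C\sqrt t\log(t+1)+Ct^{1/4}\nu_1^{1/2}\big)$.
\item Let $\alpha\in\{1,2\}$ and fix $\nu$. Then each $u_\mu$ is a rational function of $n$, whose denominator
divides $\prod_{j=1}^t\prod_{|l|\le Ct^2}(\alpha jn+l)$.
\end{enumerate}
Here $C$ is an absolute constant.
\end{prop}

\begin{proof}
Let $F$ be homogeneous. The cross term in $\cL(g_aF)$ is
$$
\sum_{i,j\ge1}p_{i+j}g_{a-i}\,\partial_jF
=\sum_{j\ge1}\Big(\alpha(a+j)g_{a+j}-\sum_{l=1}^jp_lg_{a+j-l}\Big)\partial_jF .
$$
With $L_i=\sum_{l\ge1}p_l\partial_{i+l}$, it follows that
$$
\cL(g_aF)=g_a\Big(\alpha\tbinom a2+\cL-\deg F\Big)F+\sum_{i\ge1}g_{a+i}\big(\alpha(a+i)\partial_i-L_i\big)F .
$$
Put $F_0=Q_\nu$. The sum $\sum_{j=0}^tg_{a+j}F_j$, with $\deg F_j=t-j$, is therefore an eigenfunction of $\cL$ with
eigenvalue $c_\alpha(\lambda)$, provided that
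\begin{equation}\label{eq:rec}
\Big(\alpha\tbinom{a+j}2+\cL-(t-j)-c_\alpha(\lambda)\Big)F_j
=-\sum_{i=1}^j\big(\alpha(a+j)\partial_i-L_i\big)F_{j-i}\qquad(1\le j\le t).
\end{equation}
The span of the $Q_\mu$ with $\mu\subset\nu$ is stable under $\cL$ and $\partial_i$. It is stable under $L_i$ as well, since
$$
[\partial_i,\cL]=iL_i+\frac{\alpha i}2\sum_{l+l'=i}\partial_l\partial_{l'}+\frac{\alpha-1}2\,i(i-1)\partial_i .
$$
For $\mu\subset\nu$ with $|\mu|=t-j$, the operator on the left of \eqref{eq:rec} multiplies $Q_\mu$ by
\begin{equation}\label{eq:gap}
c_\alpha((a+j,\mu))-c_\alpha(\lambda)
=\alpha\Big(ja+\tbinom j2\Big)+j-c_\alpha(\nu)+c_\alpha(\mu)
\ge\frac\alpha2\,j\,(a-\nu_1+j)>0 ,
\end{equation}
because each box of $\nu/\mu$ contributes at most $\alpha(\nu_1-1)$ to $c_\alpha(\nu)$.
Hence \eqref{eq:rec} can be solved recursively in this span.
By Pieri's rule, the resulting eigenfunction is a combination of the $Q_{(n-|\mu|,\mu)}$ with $\mu\subset\nu$, in which
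$Q_\lambda$ has coefficient $1$. By \eqref{eq:gap} it equals $Q_\lambda$. This proves \eqref{eq:row}.
Part 2 follows, since the $j$-th step divides by an expression $\alpha jn+l$ with $|l|\le Ct^2$.

For part 1, note that $\sum_i\|\partial_iF\|^2=\alpha^{-1}(\deg F)\|F\|^2$ and
$\langle G,L_iF\rangle=\alpha\sum_l\langle\partial_lG,\partial_{i+l}F\rangle$.
Thus $\|\partial_i\|\le\sqrt{t/\alpha}$ and $\|L_i\|\le t\le a\sqrt t$ in degrees at most $t$.
From \eqref{eq:rec} and \eqref{eq:gap} we obtain
$$
\|F_j\|\le\frac{C\sqrt t\,(a+j)}{j(a-\nu_1+j)}\sum_{i<j}\|F_i\|
\le C\sqrt t\Big(\frac1j+\frac{\nu_1}{j^2}\Big)\sum_{i<j}\|F_i\| .
$$
Therefore $\sum_j\|F_j\|\le\|Q_\nu\|\prod_{j=1}^t(1+C\sqrt t/j)(1+C\sqrt t\,\nu_1/j^2)$. We conclude by the inequality
\begin{equation}\label{eq:sinh}
\prod_{j\ge1}(1+x/j^2)\le e^{\pi\sqrt x},
\end{equation}
by \eqref{eq:b}, and by the fact that $\nu$ has at most $e^{C\sqrt t}$ subdiagrams.
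\end{proof}

Let $\mult_l(\rho)$ be the multiplicity of $l$ in $\rho$. Pairing \eqref{eq:row} with $p_\rho$ gives
\begin{equation}\label{eq:charpoly}
\langle Q_\lambda,p_\rho\rangle=\sum_{\mu\subset\bar\lambda}u_\mu\sum_{\sigma\vdash|\mu|}
\langle Q_\mu,p_\sigma\rangle\prod_l\binom{\mult_l(\rho)}{\mult_l(\sigma)} .
\end{equation}

\section{Analogue of the Fomin-Lulov bound}\label{sec:FL}

\begin{thm}\label{thm:FL}
For $m\ge2$ and $\eps>0$ there is a constant $C$ such that, for all multiples $n$ of $m$ and all $\lambda\vdash n$,
$$
|\omega^\lambda_{(m^{n/m})}|\le C\,D_\lambda^{-\frac12+\frac1{2m}+\eps}.
$$
\end{thm}

Put $\xi_\lambda=\langle Q^{(2)}_\lambda,p_m^{|\lambda|/m}\rangle$ if $m$ divides $|\lambda|$, and $\xi_\lambda=0$ otherwise.
Since $\binom{n/m}{t/m}^m\le\binom nt$, equation \eqref{eq:charpoly} implies
\begin{equation}\label{eq:xirec}
|\xi_\lambda|\le\sum_{\mu\subset\bar\lambda}|u_\mu|\binom{|\lambda|}{|\mu|}^{1/m}|\xi_\mu| .
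\end{equation}

\begin{lem}\label{lem:xi}
For every $\eps>0$ we have $|\xi_\lambda|\le Ce^{\eps|\lambda|}D_\lambda^{\frac1{2m}+\eps}$, with $C$ independent of $\lambda$.
\end{lem}

\begin{proof}
Fix $0<\delta<1/10$. We may assume that $n=|\lambda|$ is large. Put $T=n^{1/2+\delta}$, and for a diagram $\beta$ put
$$
\Omega_\beta=\prod_{(i,j)\in\beta}\max(j,i/2),\qquad R_\beta=|\xi_\beta|^m\,\Omega_\beta/|\beta|! .
$$
Let $\lambda^*$ consist of the boxes of $\lambda$ with $\max(j,i/2)<T$, and let $t^*=|\lambda^*|$.

\emph{Step 1: $R_\lambda\le e^{o(n)}n^{2\delta t^*}$.}
Let $\beta\subset\lambda$ have $l$ boxes, and suppose that $\max(\beta_1,\beta_1'/2)\ge T$.

Assume first that $a:=\beta_1\ge\beta_1'/2$. By \eqref{eq:xirec} and Proposition \ref{prop:row}, some $\mu\subset\bar\beta$ satisfies
$$
|\xi_\beta|^m\le\exp(Can^{-\delta/2})\binom l{|\mu|}|\xi_\mu|^m .
$$
Shifting a box $(i,j)$ by one step multiplies $\max(j,i/2)$ by at most $1+2/\max(i,j)$, and the sum of $1/\max(i,j)$
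over a diagram with at most $n$ boxes is at most $3\sqrt n$. Hence
$$
\Omega_\beta\le e^{C\sqrt n}a!\,\Omega_{\bar\beta}\le e^{C\sqrt n}a!\,a^{l-a-|\mu|}\Omega_\mu
\le e^{C\sqrt n}(l-|\mu|)!\,\Omega_\mu .
$$
We obtain
\begin{equation}\label{eq:Rstep}
R_\beta\le\exp(Can^{-\delta/2})R_\mu,\qquad \mu\subset\beta,\quad|\mu|\le l-a .
\end{equation}

Assume next that $a:=\beta_1'>2\beta_1$. We apply Proposition \ref{prop:row} to $\beta'$ with $\alpha=1/2$, and return to
$\alpha=2$ by \eqref{eq:dual} and \eqref{eq:b}. Now $\mu$ lies in $\beta$ without its first column, and the bound for
$|\xi_\beta|^m$ acquires the factor $2^{l-|\mu|}$. On the other hand,
$\Omega_\beta\le e^{C\sqrt n}2^{-a}a!\,(a/2)^{l-a-|\mu|}\Omega_\mu$. So \eqref{eq:Rstep} holds again.

Starting from $\lambda$, we repeat this until we reach a diagram $\beta\subset\lambda^*$, say with $t$ boxes.
The numbers $a$ add up to at most $n$, so $R_\lambda\le e^{o(n)}R_\beta$.
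The Cauchy-Schwarz inequality and $b_\beta\le1$ give $\xi_\beta^2\le(2t)^{t/m}$, whence $R_\beta\le(4T/\sqrt t)^t$.
This is at most $n^{2\delta t}$ if $t\ge n^{1-\delta}$, and at most $e^{o(n)}$ otherwise.

\emph{Step 2: $n!/\Omega_\lambda\le e^{o(n)}n^{3\delta t^*}B_\lambda$.}
We compare the product in \eqref{eq:B} with $\Omega_\lambda$. Since $\lambda'_j\le n/j$, the $i$-th row contributes at most
$$
\lambda_i!\prod_{j\le\lambda_i}\Big(1+\frac n{j(\lambda_i-j+1)}\Big)\le e^{2\pi\sqrt n}\lambda_i!
$$
by \eqref{eq:sinh}. We use this for $i\le n/T$. In the same way, for each $j\le n/T$, the remaining boxes of the $j$-th column
contribute at most $e^{C\sqrt n}\prod(i/2)$. The total loss so far is $\exp(Cn^{1-\delta})$.
Every other box has $i,j>n/T$, and so $\lambda_i,\lambda_j'<T$. It lies in $\lambda^*$, and its factor in \eqref{eq:B} is at most
$2T\le n^{3\delta}j$.

\emph{Step 3: $n^{t^*}\le e^{o(n)}D_\lambda^2$.}
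This is clear if $t^*<n^{1-\delta}$. Otherwise, as the hooks of $2\lambda^*$ have length at most $4T$, we have
$D_\lambda\ge(t^*/2eT)^{2t^*}\ge n^{t^*/2}$.

The three steps and \eqref{eq:BD} give $|\xi_\lambda|^m\le e^{o(n)}D_\lambda^{1/2+10\delta}$, uniformly in $\lambda$.
Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FL}]
Let $k=\lev(\lambda)$. By Lemma \ref{lem:dim} we have $D_\lambda\ge e^{ck}$ for large $n$.
It is therefore enough to prove the bound with an extra factor $e^{4\eps k}$.
If $k>n/4$, this follows from \eqref{eq:B}, \eqref{eq:BD}, and Lemma \ref{lem:xi} with $\eps/2$.

Let $k\le n/4$ and $\nu=\bar\lambda$. Proposition \ref{prop:row} gives $\sum|u_\mu|\le\exp(Ck^{3/4})$.
By \eqref{eq:xirec} and Lemma \ref{lem:xi},
$$
|\xi_\lambda|\le Ce^{2\eps k}\binom nk^{1/m}D_\nu^{\frac1{2m}+\eps}.
$$
Also, by \eqref{eq:B} and \eqref{eq:BD},
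\begin{equation}\label{eq:Blow}
B_\lambda=\binom nkB_\nu\prod_{j\le\nu_1}\Big(1+\frac{\nu_j'/2}{\lambda_1-j+1}\Big)^{-1}
\ge c\,e^{-\eps k}\binom nkD_\nu^{1/2}.
\end{equation}
It remains to use $D_\nu\le D_\lambda\le\binom{2n}{2k}D_\nu\le(2k+1)\binom nk^2D_\nu$.
\end{proof}

\section{Random tilings}\label{sec:main}

Call $n$, and also $N=2n$, \emph{admissible} if every $m_i$ divides $n$. Put $\rho_i=(m_i^{n/m_i})$ and
$$
X_n=\{(s_1,\dots,s_r)\in\cM^r\mid (s_i,s_{i+1})\text{ has type }\rho_i\text{ for all }i\}.
$$
Every element of finite order in $W$ is conjugate into one of the dihedral groups $\langle s_i,s_{i+1}\rangle$.
So $X_n$ is the set of actions of $W$ on $\{1,\dots,N\}$ with torsion-free stabilizers.
We give $X_n$ the uniform probability. Let $V=V_{(N-1,1)}$, let $\pi_n$ be the random representation of $W$ on the complexification of $V$,
and let $\fix(\gamma)=1+\Tr\pi_n(\gamma)$ be the number of fixed points of $\gamma$.

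An element $\gamma\in W$ of infinite order is a translation or a glide reflection along a line, its \emph{axis}.
We call $\gamma$ \emph{ordinary} if it generates the stabilizer of its axis in $W$.
Let $\cE$ be the set of all other elements, including those of finite order.

\begin{thm}\label{thm:main}
The following hold as $n\to\infty$ through admissible values.
\begin{enumerate}
\item $\displaystyle|X_n|=\big(1+O(n^{-1})\big)\prod_{i=1}^r\frac{2^nn!}{(2m_i)^{n/m_i}(n/m_i)!}$.
\item For each $\gamma\ne e$, the mean $\bE\fix(\gamma)$ is bounded. It is $1+O(n^{-1})$ if $\gamma$ is ordinary.
\item Let $x$ be a square matrix over $\bC[W]$. Then $\|\pi_n(x)\|\to\|\reg(x)\|$ in probability. Moreover,
$$
\bP\big(\|\pi_n(x)\|\ge\|\reg(x)\|+\eps\big)\le\frac{C_x}{\eps^{34}\,n}\qquad(0<\eps<1).
$$
\end{enumerate}
\end{thm}

Part 2 implies that, for each radius, the expected number of tiles whose neighbourhood differs from that in $\bH$ is bounded.

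\begin{cor}\label{cor:main}
Let $\Sigma_n$ be the surface glued according to a uniform element of $X_n$.
\begin{enumerate}
\item $\Sigma_n$ is connected with probability $1-O(n^{-1})$. The number of torsion-free subgroups of index $2n$ in $W$ is
$(1+O(n^{-1}))|X_n|/(2n-1)!$.
\item The first positive eigenvalue of the Laplacian on $\Sigma_n$ converges in probability to the minimum of $1/4$ and the
first positive Neumann eigenvalue of $P$.
\item Let $1/d+1/d'<1/2$. Choose uniformly a rooted map with $2n$ flags on a closed connected surface, with all vertices of degree $d$
and all faces of degree $d'$; loops and multiple edges are allowed. The largest modulus of a non-trivial adjacency eigenvalue of
its graph converges in probability to the spectral radius of the $d$-regular tiling of $\bH$ by $d'$-gons.
\end{enumerate}
\end{cor}

\section{Expansion in $1/N$}\label{sec:expansion}

Let $\bE_0$ denote the mean over \emph{independent} uniform matchings $s_1,\dots,s_r$. By \eqref{eq:kernel},
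\begin{equation}\label{eq:Z}
Z_n:=\bE_0\prod_iK_{\rho_i}(s_i,s_{i+1})=\sum_{\lambda\vdash n}D_\lambda\prod_i\omega^\lambda_{\rho_i},
\end{equation}
and $|X_n|$ is $Z_n$ times the product in part 1 of Theorem \ref{thm:main}.
By \eqref{eq:kappa} and Theorem \ref{thm:FL}, the term of $\lambda$ is $O(D_\lambda^{-\kappa/2})$.
Hence $Z_n\to1$ by \eqref{eq:zeta}. From now on $n$ is so large that $1/2\le Z_n\le2$.

Let $K^{\le k}_\rho$ be the part of \eqref{eq:kernel} with $\lev(\lambda)\le k$. For a word $w$ in the letters $s_i$, put
$$
\Psi_{w,k}(N)=\bE_0\Big[(\fix(w)-1)\prod_iK^{\le k}_{\rho_i}(s_i,s_{i+1})\Big].
$$

\begin{lem}\label{lem:rational}
There are integers $C_1,C_2$, depending only on $P$, with the following property.
Let $q\ge1$ and $k=C_1q$, let $w$ have length at most $q$, and let $N\ge C_2q^3$ be admissible. Then
$$
|Z_n\bE\Tr\pi_n(w)-\Psi_{w,k}(N)|\le N^{-3q}.
$$
In this range $\Psi_{w,k}$ is a rational function of $N$. It has a denominator independent of $w$,
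of degree $O(q^4)$, whose roots are real and $O(q^2)$.
\end{lem}

\begin{proof}
Without the truncation, $\Psi_{w,k}$ would equal $Z_n\bE\Tr\pi_n(w)$.
By listing the trajectory of a fixed point, we write $\fix(w)-1$ as a signed sum of at most $N^q+1$ products $\prod_i\Pi_i(s_i)$.
Here each $\Pi_i$ is the indicator that a matching contains certain blocks, and all blocks in one product involve at most $q$ points.
Regard $\Pi_i$ as a multiplication operator. Expanding the kernels, we obtain terms
$$
\omega^{\lambda^1}_{\rho_1}\cdots\omega^{\lambda^r}_{\rho_r}\,
\Tr(\Pi_1E_{\lambda^1}\cdots\Pi_rE_{\lambda^r}).
$$
All these operators commute with a copy of $S_{N-q}$. So the term vanishes unless the diagrams $2\lambda^i$ have a common
subdiagram with $N-q$ boxes. Given $\lambda^j$, there are at most $N^{2qr}$ such tuples, and their dimensions agree up to a factor $N^q$.
The trace is at most $D_{\lambda^j}$ in modulus. By Theorem \ref{thm:FL}, the omitted terms add up to at most
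$N^{Cq}\sum_{\lev(\lambda)>k}D_\lambda^{-\kappa/2}$. The first assertion now follows from \eqref{eq:zeta}.

Fix $\bar\lambda$, of size at most $k$. Then $D_\lambda$ is a polynomial in $N$. By the equality in \eqref{eq:Blow},
$1/B_\lambda$ is rational, with $O(k)$ factors $N+l$, $|l|\le Ck$, in the denominator.
We apply \eqref{eq:charpoly} and part 2 of Proposition \ref{prop:row}.
For $\rho=\rho_i$, the product of binomial coefficients in \eqref{eq:charpoly} is a polynomial in $N$.
When $\rho$ is the type of $(s_i,s_{i+1})$, it counts the copies of a fixed edge-coloured graph with $O(k)$ edges.

The $\bE_0$-mean of a product of such counts and $\fix(w)$ is a sum over the ways of identifying vertices.
Each non-zero term is a constant multiple of
$$
N(N-1)\cdots(N-v+1)\prod_{i=1}^r\prod_{j=1}^{e_i}(N-2j+1)^{-1},\qquad v,e_i=O(k).
$$
Hence $\prod_{j\le k}\prod_{|l|\le Ck^2}(jN+l)^{Ck}$ is a common denominator.
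\end{proof}

For $y\in\bC[W]$, or a matrix over $\bC[W]$, let $\|y\|_*$ be the supremum of its norms in all unitary representations.

\begin{prop}\label{prop:master}
There are linear forms $\tau_0,\tau_1$ on $\bC[W]$ such that, for every $y$ supported on elements of length at most $q$, $q\ge1$,
$$
\Big|\frac{Z_n}N\,\bE\Tr\pi_n(y)-\tau_0(y)-\frac{\tau_1(y)}N\Big|\le\frac{Cq^{32}}{N^2}\|y\|_*,\qquad
|\tau_1(y)|\le Cq^{16}\|y\|_* .
$$
The constant $C$ depends only on $P$.
\end{prop}

\begin{proof}
Let $\|y\|_*=1$. Then $\sum_\gamma|y(\gamma)|\le(r+1)^q$. Choose a shortest word for each $\gamma$, and define a rational
function by $\Phi(1/N)=N^{-1}\sum_\gamma y(\gamma)\Psi_{\gamma,k}(N)$.
Let $M$ be the first admissible value of $N$ above $C_3q^8$, where $C_3$ is large. By Lemma \ref{lem:rational},
\begin{equation}\label{eq:Phi}
\big|\Phi(1/N)-N^{-1}Z_n\bE\Tr\pi_n(y)\big|\le N^{-2},\qquad|\Phi(1/N)|\le3
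\end{equation}
for admissible $N\ge M$. In particular $\Phi$ is regular at $0$. Thus $\Phi=\phi/\psi$ with polynomials of degree at most $d=O(q^4)$,
where $\psi(z)=\prod(1-\zeta z)$ and $\zeta=O(q^2)$.
On $I=[0,1/M]$ we have $1/2\le\psi\le2$, $|\psi'|\le Cq^6$ and $|\psi''|\le Cq^{12}$.

Markov's inequality states that $\|\phi'\|_I\le2d^2M\|\phi\|_I$. Every point of $I$ is within $C/M^2$ of a point $1/N$ as in \eqref{eq:Phi}.
Hence $\|\phi\|_I\le6+Cd^2\|\phi\|_I/M$, and so $\|\phi\|_I\le12$ for large $C_3$.
Two applications of Markov's inequality now give $\|\Phi'\|_I\le Cq^{16}$ and $\|\Phi''\|_I\le Cq^{32}$.

Put $\tau_0(y)=\Phi(0)$ and $\tau_1(y)=\Phi'(0)$. For $N\ge M$ the claim follows from Taylor's formula.
For $N<M$ the left side is at most $C+Cq^{16}/N\le Cq^{32}/N^2$.
Being coefficients of an asymptotic expansion, $\tau_0$ and $\tau_1$ are linear and independent of the choices made.
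\end{proof}

\section{Billiard paths and the first two coefficients}\label{sec:billiard}

\begin{prop}\label{prop:tau}
We have $\tau_0(e)=1$ and $\tau_0(\gamma)=0$ for $\gamma\ne e$. If $\gamma$ is ordinary, then $\tau_1(\gamma)=0$.
\end{prop}

\subsection{Two local estimates}

The $S_N$-invariants of $V_\mu\otimes V\otimes V_{\mu'}$ embed in $\mathrm{Hom}_{S_{N-1}}(V_\mu,V_{\mu'})$.
So they vanish unless the levels of $\mu,\mu'$ differ by at most one, and their dimension is bounded when the levels are bounded.
They also vanish if both levels are zero. In this section primes do not denote transposition.

\begin{lem}[crossing]\label{lem:cross}
For $i\in\mathbb Z/4$, let $T_i\in V_{\mu^i}\otimes V\otimes V_{\mu^{i+1}}$ be an invariant unit vector, and let $d_i=f^{\mu^i}$.
Let $A$ be the number obtained by contracting $T_{i-1}$ with $T_i$ along $V_{\mu^i}$, and $T_i$ with $T_{i+2}$ along $V$. Then
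$$
|A|\le(d_1d_3)^{-(\pi-\theta)/2\pi}(d_2d_4)^{-\theta/2\pi}\qquad(0\le\theta\le\pi).
$$
\end{lem}

\begin{proof}
By Schur's lemma, $T_1$ and $T_2$, viewed as maps on $V_{\mu^2}$, are $d_2^{-1/2}$ times isometries.
Their contraction along $V_{\mu^2}$ thus has norm $d_2^{-1/2}$. That of $T_3,T_4$ along $V_{\mu^4}$ has norm $d_4^{-1/2}$.
Hence $|A|\le(d_2d_4)^{-1/2}$, and by symmetry $|A|\le(d_1d_3)^{-1/2}$. Take a geometric mean.
\end{proof}

\begin{lem}[mirror]\label{lem:mirror}
Let $2\lambda,2\lambda',\mu\vdash N$ have bounded levels $h,h',h_\mu$.
Let $T\in V_{2\lambda}\otimes V\otimes V_\mu$ and $T'\in V_{2\lambda'}\otimes V\otimes V_\mu$ be invariant unit vectors,
viewed as maps to $V\otimes V_\mu$. For $s\in\cM$ put $A=\langle Tv_s^\lambda,(s\otimes1)T'v_s^{\lambda'}\rangle$. Then
$$
|A|\le CN^{-(h+h')(\pi-\theta)/2\pi-h_\mu\theta/\pi}\qquad(0\le\theta\le\pi/2).
$$
\end{lem}

\begin{proof}
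Schur's lemma gives $|A|\le(D_\lambda D_{\lambda'})^{-1/2}$, which suffices if $h_\mu\le(h+h')/2$.
The numbers $h,h'$ are even and within one of $h_\mu$. So the remaining case is $h=h'=h_\mu-1$,
and there we must show that $|A|\le CN^{-h-1/2}$.

By invariance we may take $s=(1\ 2)\cdots(N-1\ N)$. Write $v=v_s^\lambda$, $v'=v_s^{\lambda'}$, and
$T=\sum_xe_x\otimes U_x$ with $U_x:V_{2\lambda}\to V_\mu$. Define $U_x'$ in the same way.
The map $U_N$ commutes with $S_{N-1}$ and has Hilbert-Schmidt norm $N^{-1/2}$.
The restrictions of $V_{2\lambda}$ and $V_\mu$ have only one common constituent. It has level $h$, and arises from $\mu$ by removing
a box below the first row. Therefore
$$
\|U_N\|,\ \|U'_N\|\le CN^{-(h+1)/2},\qquad J_NU_N=c_0U_N\quad\text{with }c_0=O(1).
$$
Let $\sigma=(N-1\ N)$, $w=U_Nv$ and $w'=U'_Nv'$. The centralizer of $s$ is transitive on points, contains $\sigma$, and fixes $v,v'$.
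Hence $A=N\langle w,\sigma w'\rangle$. The relation $J_N\sigma=\sigma J_{N-1}+1$ gives
$$
(c_0-N)\langle w,\sigma w'\rangle=\langle w,\sigma U'_N(J_{N-1}-N)v'\rangle+\langle w,w'\rangle .
$$
Since $c_2(\lambda')=n^2+O(n)$ and $0\le N-J_{N-1}\le2N$, equation \eqref{eq:JM} shows that
$$
\|(N-J_{N-1})v'\|^2\le2N\langle v',(N-J_{N-1})v'\rangle=O(N).
$$
Thus $|\langle w,\sigma w'\rangle|\le CN^{-h-3/2}$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tau}}

We have $\tau_0(e)=\lim Z_n=1$. If $\gamma\neq e$ has finite order, then $\fix(\gamma)=0$, so $\tau_0(\gamma)=0$.
Fix $\gamma$ of infinite order and a small $\eps>0$. Below, \emph{bounded} means bounded in terms of $\gamma$ and $P$ only,
and $O(\eps)$ has the same meaning. Constants in front of powers of $N$ may also depend on $\eps$.

\emph{Step 1: the path.}
Call the fixed lines of reflections in $W$ \emph{walls}. Take points $z_1,z_2,\gamma z_1$ in this order on the axis.
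Move $z_1,z_2$ slightly into general position, and form the $\gamma$-invariant broken line through them.
It avoids the vertices of the tiling and crosses walls transversally.
The number $q$ of crossings per period is bounded, because a segment crosses each wall at most once.

Folding one period into $P$ gives a closed billiard path with $q$ bounce points and two small bends.
The sides which it hits spell a word $w$ conjugate to $\gamma$.
We move the bounce points along the sides, and the bends inside $P$, very slightly and generically.
Then the bounce points are distinct, and the path has only transversal double points.
We may arrange that the bends, and the errors in the law of reflection, are at most $\eps$.

Let $\cG$ be the connected plane graph formed by the path. Its vertices are the bounce points and the double points.
It cuts $P$ into a bounded number of faces, all of them discs.
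A face is \emph{outer} if it is bordered by an arc of $\partial P$, and \emph{inner} otherwise.
As $\cG$ is connected, an outer face has exactly one such arc, which joins two neighbouring bounce points.

\emph{Step 2: the state sum.}
Attach independent uniform permutations $g_e\in S_N$ to the edges of $\cG$, and independent uniform matchings $s_p$ to the bounce points.
Let $g_f$ be the product of the $g_e^{\pm1}$ along the part of the boundary of $f$ which lies in $\cG$. For an inner face put
$$
w_f=\sum_{\mu\vdash N}f^\mu\chi^\mu(g_f)=N!\cdot\mathbf 1[g_f=1].
$$
For an outer face between bounce points $p,p'$, containing the set $I_f$ of corners of $P$, put
$$
w_f=\sum_{\lambda\vdash n}D_\lambda\Big(\prod_{i\in I_f}\omega^\lambda_{\rho_i}\Big)
\langle v^\lambda_{s_p},g_fv^\lambda_{s_{p'}}\rangle .
$$
If $I_f\ne\emptyset$, we restrict this sum to $\lev(\lambda)\le k$, with $k=C_1q$.
Let $g$ be the product of the $g_e$ and the $s_p$ in the order in which the path meets them. We claim that
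\begin{equation}\label{eq:state}
\Psi_{w,k}(N)=\bE\Big[\Tr_V(g)\prod_fw_f\Big].
\end{equation}
Indeed, the product of the inner weights has mean one. It conditions the $g_e$ to be of the form $a_va_{v'}^{-1}$, where $v,v'$ are the ends of $e$
and $a_v\in S_N$. After replacing each $s_p$ by $a_p^{-1}s_pa_p$, we may take all $g_e=1$.
An outer face without corners then forces $s_p=s_{p'}$. Any other outer face gives the kernel of the product of the operators
$K^{\le k}_{\rho_i}$, $i\in I_f$. This proves \eqref{eq:state}.

Expand the weights, so that each face carries a representation $V_{\mu_f}$, where $\mu_f=2\lambda$ on outer faces. Put $h_f=\lev(\mu_f)$.
Each $g_e$ now occurs three times: in $V$, and in the representations on the two sides of $e$.
Its mean in their tensor product is $\sum T\otimes T$, over an orthonormal basis of invariants.
We assign one copy of $T$ to each end of $e$.
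The labels of faces containing corners have level at most $2k$, and levels change by at most one across an edge.
So all $h_f$ are bounded, and \eqref{eq:state} is a sum of a bounded number of terms
\begin{equation}\label{eq:term}
\prod_ff^{\mu_f}\ \prod_{i=1}^r\omega^{\lambda(i)}_{\rho_i}\ \prod_vA_v .
\end{equation}
Here $2\lambda(i)$ is the label of the face containing the $i$-th corner.
The factor $A_v$ is the number in Lemma \ref{lem:cross} at a double point.
At a bounce point it is the number in Lemma \ref{lem:mirror}, which does not depend on $s_p$.

\emph{Step 3: the Gauss-Bonnet formula.}
At a double point, the four faces have angles $\theta,\pi-\theta,\theta,\pi-\theta$.
At a bounce point, the three faces have angles $\theta,\pi-2\theta,\theta$, up to $O(\eps)$. At the $i$-th corner the angle is $\pi/m_i$.
Lemma \ref{lem:cross}, Lemma \ref{lem:mirror} and Theorem \ref{thm:FL} now all say the same thing:
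an angle $\vartheta$ of a face $f$ contributes a factor of order at most $N^{-h_f(\pi-\vartheta)/2\pi+O(\eps)}$.
The face itself contributes $f^{\mu_f}=O(N^{h_f})$. The exterior angles $\pi-\vartheta$ of $f$ add up to
$2\pi+\mathrm{Area}(f)+O(\eps)$. Hence \eqref{eq:term} is at most
\begin{equation}\label{eq:area}
C\,N^{-\frac1{2\pi}\sum_fh_f\mathrm{Area}(f)+O(\eps)}.
\end{equation}
By Lemma \ref{lem:rational} and Proposition \ref{prop:master}, $\Psi_{w,k}(N)=N\tau_0(\gamma)+\tau_1(\gamma)+O(N^{-1})$.
Taking $\eps$ small, we obtain $\tau_0(\gamma)=0$.

Suppose that $\gamma$ is ordinary. Then its axis is not a wall, and the translates of the axis form a locally finite family.
Choose a closed disc, centred on the axis, which meets no wall and no other translate, and take $z_1,z_2$ outside the translates of this disc.
The broken line is invariant under the whole stabilizer of the axis.
So, if the perturbations are small, the image of the disc in $P$ is crossed by exactly one segment of the path, which passes near its centre.
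The faces on the two sides of this segment have areas bounded below independently of $\eps$, and at least one of them has $h_f\ge1$.
For small $\eps$ the exponent in \eqref{eq:area} is therefore negative, and $\tau_1(\gamma)=0$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Parts 1 and 2 follow from \eqref{eq:Z} and Propositions \ref{prop:master} and \ref{prop:tau}.
For part 3 we must show that $\cE$ is too thin to produce eigenvalues.

\subsection{Walks ending in $\cE$}

The next lemma extends the estimate for proper powers in \cite{MPH} to reflections and half-turns.

\begin{lem}\label{lem:thin}
Let $y\in\bC[W]$ have nonnegative coefficients. Then
$\sum_{\gamma\in\cE}y^p(\gamma)\le Cp^C\|\reg(y)\|^p$ for all $p\ge1$, where $C$ depends on $y$.
\end{lem}

\begin{proof}
Fix $o\in P$. We claim that every $\gamma\in\cE$ can be written as $g_1g_2\cdots g_6$, where $g_6=g_1^{-1}$,
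\begin{equation}\label{eq:aligned}
\sum_{i=1}^6d(o,g_io)\le d(o,\gamma o)+C,
\end{equation}
and $(g_2,g_3,g_4,g_5)$ has one of the following forms:
\begin{itemize}
\item[(a)] $(u,e,e,e)$, where $u$ fixes a point of $P$ or stabilizes the wall through a side of $P$;
\item[(b)] $(u,u,u^{l-2},e)$, where $l\ge2$ and $u$ has infinite order;
\item[(c)] $(u,au^{-1},v,bv^{-1})$, where $a$ and $b$ each fix a point of $P$.
\end{itemize}
Let $z$ be the nearest point to $o$ on the axis of $\gamma$, or on its fixed set if $\gamma$ has finite order.
Non-zero translation lengths and rotation angles in $W$ are bounded below. Hyperbolic trigonometry therefore gives
$2d(o,z)+d(z,\gamma z)\le d(o,\gamma o)+C$. We choose $g_1$ with $z\in g_1P$.

If $\gamma$ has finite order, we are in case (a). The same holds if the axis is a wall, provided that we take $g_1P$ with a side on it.
Suppose that some element exchanges the two ends of the axis. Such elements are involutions.
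We can choose one of them, $\iota$, whose fixed point $c_1$ on the axis lies in the first half of $[z,\gamma z]$.
Let $c_2$ be the fixed point on the axis of the involution $\gamma\iota$. Then $z,c_1,\iota z,c_2,\gamma z$ lie in this order.
Choosing $u,v$ with $c_1\in g_1uP$ and $c_2\in\iota g_1vP$, we get (c).
In the remaining case the stabilizer of the axis is infinite cyclic, and $\gamma$ is a proper power in it. This gives (b).

In $\bH$, each point of a geodesic segment is within $C\log(l+2)$ of any path of length $l$ with the same ends
\cite[III.H.1.6]{BH}. We apply this successively, using \eqref{eq:aligned}.
It shows that a walk from $e$ to $\gamma$, with $p$ steps in the support of $y$, passes within $C\log(p+1)$ of the elements
$g_1,g_1g_2,\dots,g_1\cdots g_5$, in this order. Hence
$$
y^p(\gamma)\le\sum_{t_1+\dots+t_6=p}\ \sum_{b_1,\dots,b_5}\ \prod_{i=1}^6y^{t_i}(b_{i-1}^{-1}g_ib_i),\qquad b_0=b_6=e,
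$$
where the $b_i$ range over a ball with at most $Cp^C$ elements.
We may assume $d(o,\gamma o)\le Cp$. Then there are $O(p)$ choices for $u$ in (a), $O(p)$ for $l$ in (b), and $O(1)$ for $a,b$ in (c).
Each remaining variable, namely $g_1$ together with $u$ in (b) or $u,v$ in (c), occurs injectively in two factors of its own.
We bound any other factor by $\|y^{t_i}\|_2$, and sum over these variables by the Cauchy-Schwarz inequality.
Since $\|y^t\|_2\le\|\reg(y)\|^t$, the lemma follows.
\end{proof}

\subsection{Proof of part 3}

Passing to $\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$, we may assume that $x$ is self-adjoint and non-zero.
We scale it so that $\|\reg(x)\|=1$. Put $I=[-\|x\|_*,\|x\|_*]$. For a polynomial $h$, let $\operatorname{tr}h(x)\in\bC[W]$ be the sum of the diagonal entries of $h(x)$,
and put $\nu_j(h)=\tau_j(\operatorname{tr}h(x))$. By Proposition \ref{prop:tau}, $\nu_0$ is a spectral measure of $\reg(x)$.

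Let $h$ be smooth. Its $j$-th Chebyshev coefficient on $I$ is $O(j^{-34}\|h\|_{C^{34}(I)})$.
Applying Proposition \ref{prop:master} to each Chebyshev polynomial, we see that $\nu_1$ extends to a distribution supported in $I$, and that
\begin{equation}\label{eq:smooth}
\big|Z_n\bE\Tr h(\pi_n(x))-N\nu_0(h)-\nu_1(h)\big|\le\frac CN\|h\|_{C^{34}(I)} .
\end{equation}

We show that $\nu_1$ is supported in $[-1,1]$. Fix $l\ge1$, and put $y(\gamma)=\sum_{j=0}^l\|x^j(\gamma)\|$, where $x^j(\gamma)$ is the matrix coefficient of $\gamma$ in $x^j$.
Then $\|y\|_2\le Cl$, and $y$ is supported in a ball of radius $Cl$.
Hyperbolic groups have the rapid decay property \cite{dlH}: a function supported in the ball of radius $R$ has norm at most
$C(1+R)^C$ times its $\ell^2$-norm in the regular representation.
So $\|\reg(y)\|\le Cl^C$, with $C$ independent of $l$.
Moreover $\|x^p(\gamma)\|\le y^{\lceil p/l\rceil}(\gamma)$.
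The function $\tau_1$ vanishes outside $\cE$, and grows at most polynomially. Lemma \ref{lem:thin} therefore gives
$$
\limsup_{p\to\infty}|\nu_1(t^p)|^{1/p}\le(Cl^C)^{1/l}.
$$
Letting $l\to\infty$, we find that the Fourier transform of $\nu_1$ has exponential type at most one.
The claim follows from the Paley-Wiener-Schwartz theorem.

Now take $0\le h\le1$, vanishing for $|t|\le1+\eps/2$, equal to $1$ for $|t|\ge1+\eps$, and with $\|h\|_{C^{34}}\le C\eps^{-34}$.
Then $\nu_0(h)=\nu_1(h)=0$, and \eqref{eq:smooth} gives the probability bound.

Finally, part 2 implies that $\fix(\gamma)/N\to0$ in probability for every $\gamma\ne e$.
So the normalized moments of $\pi_n(x)$ converge in probability to those of $\reg(x)$.
The canonical trace is faithful, so $\|\pi_n(x)\|\ge1-\eps$ with probability tending to one. \qed

\subsection{Proof of Corollary \ref{cor:main}}

As $W$ is not amenable, $x=s_1+\dots+s_r$ satisfies $\|\reg(x)\|<r$. If $\Sigma_n$ is disconnected, then $\|\pi_n(x)\|=r$.
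Each subgroup of index $N$ corresponds to $(N-1)!$ transitive actions. This proves part 1.

We have $L^2(\Sigma_n)=L^2(P)\oplus(L^2(P)\otimes V)$. The first summand carries the Neumann spectrum of $P$.
On the second, the heat operator at time one is $\sum_\gamma k_\gamma\otimes\pi_n(\gamma)$, where $k_\gamma$ has kernel $p_1(z,\gamma z')$ and
$p_1$ is the heat kernel of $\bH$. The $k_\gamma$ are compact and $\sum\|k_\gamma\|<\infty$.
So this operator is approximated by matrices over $\bC[W]$, uniformly over all unitary representations.
In the regular representation it is the heat operator of $\bH$, of norm $e^{-1/4}$. This proves part 2.

For part 3 take $(m_1,m_2,m_3)=(d,2,d')$. The rooted maps in question correspond to torsion-free subgroups of index $2n$,
with vertices the orbits of $\langle s_1,s_2\rangle$. Let $\mathsf p\in\bC[W]$ be the average over this dihedral group.
The adjacency operator is $d\,\mathsf ps_3\mathsf p$, acting on the image of $\mathsf p$. Apply Theorem \ref{thm:main} to this element. \qed

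\section{The orientable case}\label{sec:orientable}

Let $\cM^+$ be the set of matchings which exchange $\{1,\dots,n\}$ and $\{n+1,\dots,2n\}$, and put $X_n^+=X_n\cap(\cM^+)^r$.
These gluings give oriented surfaces. We now also require of an admissible $n$ that $\sum_i(n-n/m_i)$ be even, as otherwise $X_n^+$ is empty.
Let $V$ be the space of vectors with sum zero on each half, and let $\pi_n^+$ be the representation on its complexification.

\begin{thm}\label{thm:orientable}
Part 3 of Theorem \ref{thm:main} holds for $\pi_n^+$, where the gluing is uniform in $X_n^+$.
In particular, part 3 of Corollary \ref{cor:main} holds for orientable maps.
\end{thm}

\begin{proof}
We repeat the proof with $\alpha=1$ and with $S_n\times S_n$ in place of $S_N$. We have
$L^2(\cM^+)=\bigoplus V_\lambda\otimes V_\lambda$. So $D_\lambda$ becomes $(f^\lambda)^2$, and $\omega^\lambda_\rho$ becomes $\chi^\lambda_\rho/f^\lambda$.
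The following changes are needed.

Theorem \ref{thm:FL} becomes the known bound $|\chi^\lambda_{(m^{n/m})}|\le C(f^\lambda)^{1/m+\eps}$, a special case of \cite[Theorem 1.2]{LaS}.
Lemma \ref{lem:dim} holds, by the same proof, with $n-\max(\lambda_1,\lambda_1')$ in place of the level and with an extra factor $2$ in \eqref{eq:zeta}.

In Lemma \ref{lem:rational} we have $\Tr\pi_n^+(w)=\fix(w)-1-(-1)^{|w|}$, and the operators commute with $S_{n-q}\times S_{n-q}$.
Up to the same error, only tuples in which all $\lambda^i$ are close to a row, or all are close to a column, contribute.
Transposing every $\lambda^i$ does not change a term, by the parity condition. So $Z_n\to2$, and we replace $Z_n$ by $Z_n/2$.
Rationality follows from Proposition \ref{prop:row} with $\alpha=1$, since a matching contains $l$ given disjoint blocks joining the two halves with probability $(n-l)!/n!$.

In the state sum the labels are pairs of partitions, and the level of a pair is the sum of the two levels.
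Lemma \ref{lem:cross} is unchanged. In the case $h=h'=h_\mu-1$ of Lemma \ref{lem:mirror}, the label $\mu$ has its extra level in one of the two factors.
Both $T$ and $T'$ then use the corresponding half of $V$. Since $s$ exchanges the halves, $A=0$.

Sections \ref{sec:billiard} and \ref{sec:proof} are otherwise unchanged. The two characters of $W$ removed from $\bC^N$ are the trivial one and the sign,
and $\mathsf p$ annihilates the sign.
\end{proof}

Restricting to the rotation subgroup, we obtain strong convergence for the Fuchsian group of signature $(0;m_1,\dots,m_r)$.
Here the action on $n$ points is uniform among those in which the $i$-th generator has cycle-type $(m_i^{n/m_i})$.

\section{Examples and open problems}\label{sec:examples}

\begin{example}
Let $\lambda=(n-m,m)$. By \eqref{eq:charpoly} and Proposition \ref{prop:row}, $\xi_\lambda=n/m+O(1)$.
The numbers $B_\lambda$ and $D_\lambda^{1/2}$ are of order $n^m$. So $\omega^\lambda_{(m^{n/m})}$ is of order $D_\lambda^{-1/2+1/2m}$,
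and the exponent in Theorem \ref{thm:FL} cannot be improved.
\end{example}

\begin{example}
Let $42$ divide $n$. The number of rooted $7$-regular triangulations with $n/7$ vertices, on all closed connected surfaces, is
$$
\big(1+O(n^{-1})\big)\,\frac{(2^nn!)^3}{(2n-1)!\;4^{n/2}\,6^{n/3}\,14^{n/7}\,(n/2)!\,(n/3)!\,(n/7)!}.
$$
Here $\kappa=1/84$. A loss of $1/252$ in the exponent of Theorem \ref{thm:FL} would remove all decay from our bound on the terms of \eqref{eq:Z}.
\end{example}

We close with two questions.
\begin{enumerate}
\item We have treated actions with torsion-free stabilizers only. Does strong convergence hold for a uniform element of $\mathrm{Hom}(W,S_N)$,
where the generators may have fixed points? One expects fractional powers of $N$ to appear, so Section \ref{sec:expansion} would have to be changed.
\item Proposition \ref{prop:row} does not depend on the type $\rho$. Does it lead to a bound for all $\omega^\lambda_\rho$,
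comparable to the character bound of Larsen and Shalev for arbitrary cycle-types?
\end{enumerate}

\end{document}
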